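\documentclass[envcountsect,envcountsame]{llncs}

\usepackage{amsmath,amssymb}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Transfer}{\mathsf{Transfer}}

\title{Testing Isomorphism of Arbitrary Graphs\\ in the Adjacency List Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We study how many degree and neighbor queries are needed to test whether two
unknown graphs with $n$ vertices and $m$ edges are isomorphic or differ in
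$\eps m$ edges under every bijection. Earlier testers in this model require the
input to belong to a restricted class, such as forests or outerplanar graphs. We
give a tester for arbitrary graphs that makes $n\cdot\poly(\eps^{-1}\log n)$
queries, no matter how large $m$ is. Given isomorphic graphs, it also finds an
approximate isomorphism. Further, we prove a lower bound of
$\Omega(\min\{n,m/\log n\})$ for all $m$ between $n$ and $\Omega(n^2)$, even when
pair queries are allowed. Hence the query complexity is $\widetilde\Theta(n)$
throughout this range of densities.
\end{abstract}

\section{Introduction}

A \emph{property tester} inspects a small part of a large object and decides
whether the object has a given property or is far from having it. When the object
is a graph, the difficulty of this task depends on how the graph is accessed and
how distance is measured. We work in the \emph{adjacency list
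model}~\cite{PR,KKR}. A \emph{degree query} returns the degree of a given vertex,
and a \emph{neighbor query} returns a given entry of its adjacency list. Degrees
are unrestricted, and distance is measured relative to the number of edges.

The property studied in this paper is isomorphism. We are given oracles for two
$n$-vertex graphs $G$ and $H$, and $m$ denotes the larger of their numbers of
edges. The \emph{cost} of a bijection $\sigma:V(G)\to V(H)$, written
$\cost(\sigma)$, is the number of vertex pairs whose adjacency is not preserved by
$\sigma$. The graphs are \emph{$\eps$-far} if every bijection has cost at least
$\eps m$. An \emph{$\eps$-tester} accepts isomorphic graphs and rejects
$\eps$-far graphs, each with probability at least $2/3$.

Kusumoto and Yoshida~\cite{KY} solved this problem with $\polylog(n)$ queries when
both graphs are forests. They restricted the input because general graphs require
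polynomially many queries, and the right polynomial has remained unknown. Sampling
edges independently in the two graphs gives a tester with
$\widetilde O(\sqrt{nm})$ queries for constant $\eps$ (see Lemma~\ref{lem:select}).
We know of no better previous bound in this model. Our main result removes the
dependence on $m$.

\begin{theorem}\label{thm:main}
In the adjacency list model, isomorphism of two arbitrary unknown graphs has an
$\eps$-tester with $n\cdot\poly(\eps^{-1}\log n)$ queries. If the graphs are
isomorphic, then with probability at least $2/3$ the tester also outputs a
bijection of cost at most $\eps m$.
\end{theorem}

Thus polylogarithmically many queries per vertex suffice on average. This is
optimal up to polylogarithmic factors, separately for each density. The lower
bound holds even with \emph{pair queries}, which ask whether two given vertices
are adjacent.

\begin{theorem}\label{thm:lower}
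There are constants $\eps_0,c>0$ such that the following holds for all large $n$
and all $m$ with $n\le m\le cn^2$. Every $\eps_0$-tester for isomorphism of two
unknown graphs with $n$ vertices and $m$ edges makes
$\Omega(\min\{n,m/\log n\})$ degree, neighbor, and pair queries.
\end{theorem}

Hence the query complexity is also $\widetilde\Theta(n)$ in the general graph
model of Kaufman, Krivelevich, and Ron~\cite{KKR}, which allows all three types of
queries. The proof of Theorem~\ref{thm:main} has the following by-product.

\begin{theorem}\label{thm:dense}
In the dense graph model, isomorphism of two unknown graphs has an $\eps$-tester
with $n\cdot\poly(\eps^{-1}\log n)$ queries.
\end{theorem}

Our testers are adaptive and have two-sided error. We only bound the number of
queries; the computation between queries uses exhaustive search.

\paragraph{Techniques}
An isomorphism gives an automorphism $\pi$ of the disjoint union of $G$ and $H$.
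Suppose for now that all degrees are $d$. We can then afford to read
$\widetilde O(n/d)$ rows of the adjacency matrix. A random set $S$ of that many
rows tells apart all vertices with significantly different neighborhoods. If we
also knew the rows in $\pi(S)$, we could match vertices by their adjacency to $S$
and to $\pi(S)$. The difficulty is that $\pi(S)$ is almost disjoint from any small
set of rows chosen in advance.

We therefore predict rows without reading them. A \emph{sketch} is a probability
distribution $\mu$ on rows together with predictions of their contents. Given a
sketch, we can search for a permutation $f$ such that the rows distributed as
$f\mu$ are explained by the same predictions with the columns reassigned. We can
also learn this reassignment. The cost is $\widetilde O(n/d)$ rows and columns,
however large the support of $\mu$ is. The automorphism $\pi$ is always a possible
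answer, but the search may return a map that is unrelated to any automorphism.

We want a sketch such that $\mu$ is almost invariant under $\pi$ and still tells
vertices apart. Spurious answers can destroy the second property. To obtain both,
we increase a potential that is invariant under all automorphisms, concave, and
strongly concave in $\mu$. If $\mu$ is far from $\pi\mu$, then moving toward
$\pi\mu$ increases the potential. Hence the search finds \emph{some} improving
direction, and it does not matter whether this direction is spurious. If $\mu$
fails to tell vertices apart, then moving toward $S$ increases the potential. The
process stops after polylogarithmically many steps.

The final sketch yields $\exp(\widetilde O(n/d))$ candidate bijections, one of
which has small cost. This is few enough to check all of them with
$\widetilde O(n)$ random edges.

\paragraph{Related works}
Babu, Khoury, and Newman~\cite{BKN} extended the tester of~\cite{KY} to outerplanar
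graphs. Both papers, like the result of Newman and Sohler~\cite{NS} on
bounded-degree hyperfinite graphs, cut the input into simple pieces. General
graphs have no such decomposition.

In the \emph{dense graph model}, only pair queries are allowed, and $\eps$-far
means that every bijection has cost at least $\eps n^2$. For two unknown graphs
and constant $\eps$, Fischer and Matsliah~\cite{FM} proved the bounds $\Omega(n)$
and $\widetilde O(n^{5/4})$. Onak and Sun~\cite{OS} improved the upper bound to
$n\cdot2^{O(\sqrt{\log n})}$. These testers give no information about graphs with
$o(n^2)$ edges. In the \emph{bounded-degree model}, Goldreich~\cite{Gol19} proved a
lower bound of $\widetilde\Omega(n^{2/3})$ for two unknown graphs, and showed that
it is tight when all components have polylogarithmic size. His
survey~\cite{Gol21} asks for the complexity of isomorphism in that model, and
points out how little is known about the general graph model.

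We use several known ideas. Enumerating the images of a small sample goes back to
Goldreich, Goldwasser, and Ron~\cite{GGR} and to Arora, Frieze, and
Kaplan~\cite{AFK}. Our growth process was suggested by the doubling argument of
Babai and Szemer\'edi~\cite{BS}. It takes the form of the Frank--Wolfe
method~\cite{FW}, with entropic smoothing as in~\cite{Nes}. The lower bound
combines the linear systems of Bogdanov, Obata, and Trevisan~\cite{BOT}, the
gadgets of Cai, F\"urer, and Immerman~\cite{CFI}, and a collision argument as
in~\cite{FM}. O'Donnell et al.~\cite{OWWZ} used such gadgets to obtain graphs that
are far from isomorphic.

\paragraph{Organization}
Section~\ref{sec:pre} fixes notation. Section~\ref{sec:sketch} introduces sketches
and the search procedure. In Section~\ref{sec:matrix}, we approximate the
automorphisms of a matrix whose rows and columns obey a common density bound.
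Section~\ref{sec:general} reduces arbitrary graphs to this case and proves
Theorem~\ref{thm:main}. Theorems~\ref{thm:dense} and~\ref{thm:lower} are proved in
Appendices~\ref{app:dense} and~\ref{app:lower}.

\section{Preliminaries}\label{sec:pre}

Graphs are simple and undirected, and $[n]=\{1,\dots,n\}$. If $\mu$ is a
distribution and $f$ is a map, then $f\mu$ is the distribution of $f(x)$ for
$x\sim\mu$. We often write $fx$ for $f(x)$. We denote Shannon entropy, with natural
logarithms, by $\Ent$.

\begin{lemma}\label{lem:entropy}
For distributions $p,q$ on a finite set and $t\in[0,1]$,
\[
\Ent((1-t)p+tq)\ge(1-t)\Ent(p)+t\,\Ent(q)+\tfrac12t(1-t)\|p-q\|_1^2 .
\]
\end{lemma}
\begin{proof}
Let $u=(1-t)p+tq$. Then $\Ent(u)-(1-t)\Ent(p)-t\,\Ent(q)$ equals
$(1-t)\mathrm{KL}(p\|u)+t\,\mathrm{KL}(q\|u)$. Apply Pinsker's inequality
$\mathrm{KL}(p\|u)\ge\frac12\|p-u\|_1^2$ to both terms. \qed
\end{proof}

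Until the end of Section~\ref{sec:matrix}, the input is a matrix
$M\in\{0,1\}^{X\times Y}$ with $|X|,|Y|\le N$, where $N\ge3$. We set $L=\ln N$. We
assume that $M$ is \emph{$h$-sparse} for a given real $h\ge1$, that is, the
fraction of ones in each row and in each column is at most $1/h$. A \emph{line
query} returns an entire row or column. An \emph{automorphism} consists of a
permutation of $X$ and a permutation of $Y$, both denoted by $\pi$, such that
$M(\pi x,\pi y)=M(x,y)$ for all $x,y$. Unless stated otherwise, a random $y$ is
uniform in $Y$ and independent of everything else.

Let $\gamma\in(0,1)$ be an accuracy parameter, to be fixed in
Section~\ref{sec:matrix}, and let
\[
k=\lceil10h\gamma^{-2}\ln(4N^2/\gamma)\rceil .
\]

\begin{lemma}\label{lem:sample}
Consider at most $2N^2$ functions $Z$ on a probability space, each with values in
$[-1,1]$ and with $\E|Z|\le4/h$. Let $\widehat Z$ be the average of $Z$ over $k$
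independent samples. With probability at least $1-\gamma$, every function
satisfies $|h\widehat Z-h\E Z|\le\gamma$.
\end{lemma}
\begin{proof}
The variance of $Z$ is at most $4/h$. By Bernstein's inequality, one function
fails with probability at most $2\exp(-k\gamma^2/(10h))\le\gamma/(2N^2)$. \qed
\end{proof}

\section{Transferring Sketches}\label{sec:sketch}

In this section, we show how predictions for some rows can be turned into
predictions for other rows.

\begin{definition}
A \emph{sketch} is a distribution $Q$ on pairs $(x,r)\in X\times\{0,1\}^Y$ such
that $\Pr_{(x,r)\sim Q}[r(y)=1]\le2/h$ for every $y\in Y$. We denote the
distribution of $x$ by $\mu_Q$. The \emph{error} of $Q$ is
\[
\err(Q)=h\Pr_{(x,r)\sim Q,\,y}[r(y)\ne M(x,y)] .
\]
\end{definition}

We regard $r$ as a prediction of row $x$. The algorithm stores sketches
explicitly, so sampling from them requires no queries. When $Q$ is clear from the
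context, $\rho_x=\E[r\mid x]\in[0,1]^Y$ denotes the average prediction of row $x$,
with $\rho_x=0$ if $\mu_Q(x)=0$.

For a sketch $Q$ and a distribution $\nu$ on $X$, we define pseudometrics on $Y$ by
\begin{align*}
\Delta_Q(y,y')&=h\Pr_{(x,r)\sim Q}[r(y)\ne r(y')],\\
\Delta_\nu(y,y')&=h\Pr_{x\sim\nu}[M(x,y)\ne M(x,y')].
\end{align*}
We write $\Delta$ for $\Delta_\nu$ when $\nu$ is uniform on $X$. Note that
$\Delta_Q\le4$ and $\Delta\le2$. A convex combination of sketches is a sketch, and
$\mu_Q$, $\err(Q)$, and $\Delta_Q$ are linear in $Q$.

\begin{lemma}\label{lem:initial}
With $k$ line queries and with probability at least $1-\gamma$, we can find a
sketch $Q_0$ such that $\err(Q_0)=0$ and $|\Delta_{Q_0}-\Delta|\le\gamma$
everywhere.
\end{lemma}
\begin{proof}
Read $k$ uniformly random rows $x_1,\dots,x_k$, and let $Q_0$ be the distribution
of $(x_j,M(x_j,\cdot))$ for uniform $j\in[k]$. Apply Lemma~\ref{lem:sample} to the
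functions $x\mapsto M(x,y)$ and $x\mapsto|M(x,y)-M(x,y')|$. \qed
\end{proof}

For a permutation $f$ of $X$ and an arbitrary map $g:Y\to Y$, let $Q^{f,g}$ be the
distribution of $(fx,r\circ g)$ for $(x,r)\sim Q$. This is a sketch whose row
distribution is $f\mu_Q$. Every automorphism $\pi$ satisfies
\begin{equation}\label{eq:auto}
\err(Q^{\pi,\pi^{-1}})=\err(Q).
\end{equation}
The next lemma finds a pair $(f,g)$ that is almost as good. The loss is additive,
which will allow us to apply the lemma many times.

\begin{lemma}[Transfer]\label{lem:transfer}
There is a procedure $\Transfer(Q,\kappa,\calF)$ that takes a sketch $Q$, a number
$\kappa\ge\err(Q)$, and a set $\calF$ of permutations of $X$. It makes
$h\cdot\poly(L/\gamma)$ line queries and returns either FAIL or a sketch $Q^{f,g}$
with $f\in\calF$. For every fixed automorphism $\pi$, the following hold with
probability at least $1-3\gamma$.
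\begin{enumerate}
\item If a sketch is returned, then its error is at most $\kappa+8\gamma$.
\item If $\pi\in\calF$, then a sketch is returned.
\end{enumerate}
\end{lemma}
\begin{proof}
We return FAIL if $\calF$ is empty. Otherwise, we perform three steps. Each uses
fresh samples, and its estimates are all accurate with probability at least
$1-\gamma$. We assume below that they are. Let $\mu=\mu_Q$. We use the identity
$|a-b|=a+b(1-2a)$ for bits $a,b$ twice.

\medskip\noindent\emph{Step 1: finding candidates.}
Read $k$ uniformly random columns $y_1,\dots,y_k$. For each $z\in Y^k$, let
$f_z\in\calF$ be a minimizer of
\begin{equation}\label{eq:empirical}
\frac hk\sum_{j=1}^k\Pr_{(x,r)\sim Q}[r(z_j)\ne M(fx,y_j)] .
\end{equation}
We call these at most $N^k$ permutations \emph{candidates}.

For $x,x'\in X$, let $Z_{x,x'}(y)=M(x',y)(1-2\rho_x(\pi^{-1}y))$. We apply
Lemma~\ref{lem:sample} to these functions and to the rows of $M$. In particular,
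we obtain $w(x):=h\E_yM(x,y)$ to within $\gamma$ for every $x$.

Up to an additive term independent of $f$, the error $\err(Q^{f,\pi^{-1}})$ equals
$h\E_{x\sim\mu}\E_yZ_{x,fx}(y)$. For the choice $z_j=\pi^{-1}y_j$, the
quantity~\eqref{eq:empirical} equals $h\E_{x\sim\mu}\widehat Z_{x,fx}$, again up to
a term independent of $f$. These two expressions differ by at most $\gamma$ for
every $f$. Hence, if $\pi\in\calF$, then by~\eqref{eq:auto} the candidate for this
$z$ satisfies
\begin{equation}\label{eq:candidate}
\err(Q^{f_z,\pi^{-1}})\le\err(Q^{\pi,\pi^{-1}})+2\gamma\le\kappa+2\gamma .
\end{equation}

\medskip\noindent\emph{Step 2: choosing $f$.}
Let
\[
a_f(y,y')=h\E_{(x,r)\sim Q}\bigl[r(y')(1-2M(fx,y))\bigr].
\]
This number lies in $[-2,2]$ by the definition of a sketch, and it can be computed
from column $y$. We have
\begin{equation}\label{eq:split}
\err(Q^{f,g})=\E_{x\sim\mu}w(fx)+\E_ya_f(y,gy).
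\end{equation}
Since $g$ need not be a permutation, it follows that
\[
\ell(f):=\min_g\err(Q^{f,g})=\E_{x\sim\mu}w(fx)+\E_y\min_{y'}a_f(y,y').
\]
We already know the first term to within $\gamma$. Read
$\lceil8\gamma^{-2}(kL+\ln(2/\gamma))\rceil$ new random columns. By Hoeffding's
inequality and the union bound, they give the second term to within $\gamma$ for
all candidates.

Choose a candidate $f$ for which the estimate of $\ell(f)$ is at most
$\kappa+4\gamma$, and return FAIL if there is none. The chosen candidate satisfies
$\ell(f)\le\kappa+6\gamma$. By~\eqref{eq:candidate}, we do not fail when
$\pi\in\calF$.

\medskip\noindent\emph{Step 3: learning $g$.}
Sample $k$ pairs $(x,r)$ from $Q$ and read the rows $fx$. The function
$r(y')(1-2M(fx,y))$ of $(x,r)$ has expected absolute value at most $2/h$. Thus
Lemma~\ref{lem:sample} gives $a_f(y,y')$ to within $\gamma$ for all $y,y'$. Let
$g(y)$ be an element $y'$ minimizing the estimate, and return $Q^{f,g}$.
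By~\eqref{eq:split}, its error is at most $\ell(f)+2\gamma\le\kappa+8\gamma$. \qed
\end{proof}

\section{When All Lines Obey the Same Density Bound}\label{sec:matrix}

The goal of this section is the following lemma.

\begin{lemma}\label{lem:matrix}
Given an $h$-sparse matrix $M$ and $\eps\in(0,1)$, we can use
$h\cdot\poly(L/\eps)$ line queries to construct a family of at most
$\exp(h\cdot\poly(L/\eps))$ sets of permutations of $Y$, called
\emph{containers}, with the following property. For every fixed automorphism
$\pi$, with probability at least $1-\eps$, there is a container $C$ such that
$\pi\in C$ and
\[
\E_y\Delta(\pi y,\sigma y)\le\eps\qquad\text{for all }\sigma\in C .
\]
\end{lemma}

We use the parameters
\begin{gather*}
\beta=\frac{\eps}{12L},\qquad \xi=\frac{\beta\eps^2}{24},\qquad
\theta=\frac{\beta\xi^2}{48},\qquad \alpha=\frac{\beta\theta}{32},\\
T=\Bigl\lfloor\frac{256L}{\theta^2}\Bigr\rfloor+1,\qquad
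\eta=\frac\theta8,\qquad \gamma=\frac{\eta}{8T}.
\end{gather*}
Note that $T$ and $1/\gamma$ are $\poly(L/\eps)$, and that
$2\eta+\gamma\le\theta/2\le\xi/2$.

\subsection{The potential}

A \emph{coupling} is a distribution $D$ on $Y\times Y$ whose two marginals are
uniform. Its mutual information $I(D)=2\ln|Y|-\Ent(D)$ lies in $[0,L]$. For a
function $u$ on $Y\times Y$, let $\ip Du$ be its expectation under $D$. Since the
marginals are uniform, every sketch $Q$ satisfies
\begin{equation}\label{eq:compare}
|\ip D{\Delta_Q}-\ip D{\Delta_{\mu_Q}}|\le2\,\err(Q).
\end{equation}
We define
\begin{gather*}
F_Q(D)=\ip D{\Delta_Q}+\beta I(D),\qquad \Phi(Q)=\min_DF_Q(D),\\
\Psi(Q)=\Phi(Q)+\beta\,\Ent(\mu_Q).
\end{gather*}
The function $\Psi$ is our \emph{potential}. The coupling supported on the
diagonal shows that $\Phi(Q)\le\beta L$. Hence $0\le\Psi(Q)\le2\beta L$.

Let $D_Q$ be a coupling that minimizes $F_Q$. Informally, it pairs each column
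with a random column that looks similar to it in the sketch. Apply
Lemma~\ref{lem:entropy} to $(1-t)D_Q+tD$, use the minimality of $D_Q$, divide by
$t$, and let $t\to0$. This gives, for every coupling $D$,
\begin{equation}\label{eq:strong}
F_Q(D)\ge\Phi(Q)+\frac\beta2\|D-D_Q\|_1^2 .
\end{equation}
The \emph{gain} of a distribution $\nu$ on $X$ is
\[
\Gamma_Q(\nu)=\ip{D_Q}{\Delta_\nu-\Delta_Q}
+\beta\bigl(\Ent(\nu)-\Ent(\mu_Q)\bigr)+\frac\beta4\|\nu-\mu_Q\|_1^2 .
\]

\begin{lemma}\label{lem:step}
For any sketches $Q$ and $Q'$,
\[
\Psi((1-\alpha)Q+\alpha Q')-\Psi(Q)\ge
\alpha\bigl(\Gamma_Q(\mu_{Q'})-2\,\err(Q')\bigr)-8\alpha^2/\beta .
\]
\end{lemma}
\begin{proof}
Let $u=\Delta_{Q'}-\Delta_Q$, so that $|u|\le4$. Take any coupling $D$ and put
$s=\|D-D_Q\|_1$. By~\eqref{eq:strong},
\begin{align*}
F_{(1-\alpha)Q+\alpha Q'}(D)=F_Q(D)+\alpha\ip Du
&\ge\Phi(Q)+\tfrac\beta2s^2+\alpha\ip{D_Q}u-4\alpha s\\
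&\ge\Phi(Q)+\alpha\ip{D_Q}u-8\alpha^2/\beta .
\end{align*}
By~\eqref{eq:compare},
$\ip{D_Q}u\ge\ip{D_Q}{\Delta_{\mu_{Q'}}-\Delta_Q}-2\,\err(Q')$. Finally, since
$\alpha\le1/2$, Lemma~\ref{lem:entropy} shows that the entropy of the row
distribution changes by at least
$\alpha(\Ent(\mu_{Q'})-\Ent(\mu_Q))+\frac\alpha4\|\mu_{Q'}-\mu_Q\|_1^2$. Combining
these bounds proves the lemma. \qed
\end{proof}

The only part of $\Gamma_Q(\nu)$ that we cannot compute from $Q$ and $\nu$ is
\[
\ip{D_Q}{\Delta_\nu}=\E_{x\sim\nu}v(x),\quad\text{where }
v(x)=h\Pr_{(y,y')\sim D_Q}[M(x,y)\ne M(x,y')]\le2 .
\]
We sample $k$ pairs from $D_Q$ and read the $2k$ columns. By
Lemma~\ref{lem:sample}, with probability at least $1-\gamma$, this gives every
$v(x)$ to within $\gamma$. We then have an explicit function $\widehat\Gamma$ with
$|\widehat\Gamma(\nu)-\Gamma_Q(\nu)|\le\gamma$ for \emph{all} $\nu$.

\subsection{Finding an almost invariant sketch}

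Algorithm~\ref{alg:ascent} moves in a direction of large gain as long as it finds
one.

\begin{algorithm}[!h]
\caption{returns a sketch, given line queries to an $h$-sparse matrix.}
\label{alg:ascent}
\begin{algorithmic}[1]
\State Compute $Q_0$ by Lemma~\ref{lem:initial}, and set $Q=Q_0$.
\For{$t=1,\dots,T$}
  \State Compute an estimate $\widehat\Gamma$ of $\Gamma_Q$ from fresh samples.
  \If{$\widehat\Gamma(\mu_{Q_0})\ge\theta$}
    \State Set $Q'=Q_0$.
  \Else
    \State Let $\calF$ be the set of permutations $f$ of $X$ with
           $\widehat\Gamma(f\mu_Q)\ge\theta$.
    \State Set $Q'=\Transfer(Q,8\gamma(t-1),\calF)$.
    \State \textbf{if} $Q'$ is FAIL \textbf{then return} $Q$. \label{line:stop}
  \EndIf
  \State Replace $Q$ by $(1-\alpha)Q+\alpha Q'$.
\EndFor
\State \textbf{return} $Q$.
\end{algorithmic}
\end{algorithm}

The algorithm makes $h\cdot\poly(L/\eps)$ line queries. If $Q_0$ happens not to be
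a sketch, we stop and output no containers.

\begin{lemma}\label{lem:final}
Fix an automorphism $\pi$. With probability at least $1-5T\gamma$, the output $Q$
of Algorithm~\ref{alg:ascent} has the following properties.
\begin{enumerate}
\item $\err(Q)\le\eta$.
\item $\|\pi\mu_Q-\mu_Q\|_1\le\xi/2$.
\item If a permutation $\tau$ of $Y$ satisfies $\E_y\Delta_Q(y,\tau y)\le3\xi$,
then $\E_y\Delta(y,\tau y)\le\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
We assume that the guarantees for $Q_0$, for each $\widehat\Gamma$, and for each
call to $\Transfer$ hold. As long as they do, induction shows that
$\err(Q)\le8\gamma(t-1)$ at the start of round $t$. Thus each call is valid, and
$\err(Q')\le8\gamma t\le\eta$. The assumption fails with probability at most
$\gamma+4T\gamma\le5T\gamma$, and the first property follows.

In every completed round, $\Gamma_Q(\mu_{Q'})\ge\theta-\gamma$. By
Lemma~\ref{lem:step}, the potential increases by at least
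\[
\alpha(\theta-\gamma-2\eta)-\frac{8\alpha^2}\beta
\ge\frac{\alpha\theta}2-\frac{\alpha\theta}4=\frac{\beta\theta^2}{128}.
\]
Completing $T$ rounds would increase it by more than $2\beta L$. Hence the
algorithm stops in Line~\ref{line:stop}. At that time $\pi\notin\calF$ by
Lemma~\ref{lem:transfer}. Writing $\mu=\mu_Q$ and $D=D_Q$, we conclude that
\begin{equation}\label{eq:stop}
\Gamma_Q(\pi\mu)\le2\theta\qquad\text{and}\qquad\Gamma_Q(\mu_{Q_0})\le2\theta .
\end{equation}

We prove the second property. Let $D'$ be the distribution of
$(\pi^{-1}y,\pi^{-1}y')$ for $(y,y')\sim D$. It is a coupling with $I(D')=I(D)$,
so the minimality of $D$ gives $\ip{D'}{\Delta_Q}\ge\ip D{\Delta_Q}$. Since $\pi$
is an automorphism, \eqref{eq:compare} gives
\[
\ip D{\Delta_{\pi\mu}}=\ip{D'}{\Delta_\mu}
\ge\ip{D'}{\Delta_Q}-2\eta\ge\ip D{\Delta_Q}-2\eta .
\]
Moreover, $\Ent(\pi\mu)=\Ent(\mu)$. Thus~\eqref{eq:stop} implies
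$\frac\beta4\|\pi\mu-\mu\|_1^2\le2\theta+2\eta\le3\theta$. That is,
$\|\pi\mu-\mu\|_1\le\xi/2$.

We turn to the third property. We have $\ip D{\Delta_Q}\le\Phi(Q)\le\beta L$,
$\Ent(\mu)\le L$, and $\Delta_{\mu_{Q_0}}=\Delta_{Q_0}$. Hence the second
inequality of~\eqref{eq:stop} gives
\[
\ip D\Delta\le\ip D{\Delta_{Q_0}}+\gamma\le2\beta L+2\theta+\gamma
\le3\beta L=\eps/4 .
\]
Let $D''$ be the distribution of $(y,\tau y')$ for $(y,y')\sim D$. It is a
coupling with $I(D'')=I(D)$. The triangle inequality for $\Delta_Q$ gives
$F_Q(D'')\le\Phi(Q)+3\xi$. By~\eqref{eq:strong},
$\|D''-D\|_1\le\sqrt{6\xi/\beta}=\eps/2$. Since $|\Delta-1|\le1$, it follows that
$\ip{D''}\Delta\le\ip D\Delta+\eps/2$. The triangle inequality for $\Delta$ now
yields
\[
\E_{y'}\Delta(y',\tau y')\le\ip D\Delta+\ip{D''}\Delta\le\eps ,
\]
as required. \qed
\end{proof}

\subsection{Proof of Lemma~\ref{lem:matrix}}

Let $Q$ be the output of Algorithm~\ref{alg:ascent}, and sample
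$(x_1,r_1),\dots,(x_k,r_k)$ from $Q$. Let $P=\{\rho_x\mid x\in X\}\cup\{0\}$. For
each $p=(p_1,\dots,p_k)\in P^k$, the container $C_p$ consists of the permutations
$\sigma$ of $Y$ with
\[
\frac hk\sum_{j=1}^k\E_y|r_j(y)-p_j(\sigma y)|\le\xi .
\]
There are at most $(N+1)^k=\exp(h\cdot\poly(L/\eps))$ containers.

Assume the conclusions of Lemma~\ref{lem:final}, and let $\mu=\mu_Q$. Let
$\rho_x^*$ be whichever of $\rho_x$ and $0$ is closer to row $x$ of $M$ in
$\ell_1$ distance, and put $e(x)=h\E_y|\rho_x^*(y)-M(x,y)|$. Comparing with $0$
gives $0\le e(x)\le1$. Comparing with $\rho_x$ gives
$\E_{x\sim\mu}e(x)\le\err(Q)\le\eta$. By the second property,
$\E_{x\sim\mu}e(\pi x)\le\eta+\xi/2$.

Define $Z(x,r)=\E_y|r(y)-\rho_{\pi x}^*(\pi y)|$. Since $M(x,y)=M(\pi x,\pi y)$,
\[
h\E_{(x,r)\sim Q}Z(x,r)\le\err(Q)+\E_{x\sim\mu}e(\pi x)\le2\eta+\xi/2 .
\]
We apply Lemma~\ref{lem:sample} to $Z$ and to the functions $|r(y)-r(y')|$, and
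assume its conclusion. Set $p_j=\rho^*_{\pi x_j}$. Then $\pi\in C_p$, because
$h\widehat Z\le2\eta+\xi/2+\gamma\le\xi$.

Take any $\sigma\in C_p$, and let $\tau=\pi^{-1}\sigma$. For all $j$ and $y$,
\[
|r_j(y)-r_j(\tau y)|\le|r_j(y)-p_j(\sigma y)|+|r_j(\tau y)-p_j(\pi\tau y)| .
\]
Average over $j$ and $y$ and multiply by $h$. As $\tau y$ is uniform, we obtain
$\E_y\Delta_Q(y,\tau y)\le2\xi+\gamma\le3\xi$. By the third property,
\[
\E_y\Delta(\pi y,\sigma y)=\E_y\Delta(y,\tau y)\le\eps .
\]
The total failure probability is at most $6T\gamma\le\eps$. \qed

\section{General Case}\label{sec:general}

We now prove Theorem~\ref{thm:main}. We first query all $2n$ degrees and reject if
the degree sequences of $G$ and $H$ differ. Thus we may assume that both graphs
have $m\ge1$ edges and that all degrees are known. We construct a list of
bijections and then select from it.

\begin{lemma}\label{lem:list}
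With $n\cdot\poly(\eps^{-1}\log n)$ queries, we can construct a list $\calL$ of at
most $\exp\bigl(\frac{n^2}m\poly(\eps^{-1}\log n)\bigr)$ bijections from $V(G)$ to
$V(H)$. If $G$ and $H$ are isomorphic, then with probability at least $0.99$, some
member of $\calL$ has cost at most $\eps m/4$.
\end{lemma}
\begin{proof}
Let $V$ and $A$ be the vertex set and the adjacency matrix of the disjoint union
of $G$ and $H$. For $a\in\{1,2,4,\dots\}$, let $V_a$ be the set of vertices with
degree in $(a/2,a]$. We call $a$ \emph{heavy} if $V_a\ne\emptyset$ and
$a\ge a_0:=\eps m/(64n)$. There are at most $J=\lceil\log_2n\rceil+1$ heavy values.
A vertex is \emph{light} if it lies in no $V_a$ with $a$ heavy. Light vertices
have degree less than $a_0$.

Let $a$ be heavy. Since the degrees sum to $4m$, we have $|V_a|\le8m/a$. We add
isolated dummy vertices to $V_a$ to obtain a set $X_a$ of size
$\lceil8m/a\rceil$. As $a<2m$, we have $|X_a|\le10m/a$. Permutations of $V_a$ are
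extended to $X_a$ by fixing the dummy vertices.

For heavy $a$ and $b$, let $M_{ab}$ be the adjacency matrix with rows $X_a$ and
columns $X_b$. Each row has at most $a$ ones and each column has at most $b$ ones.
Hence $M_{ab}$ is $h_{ab}$-sparse for $h_{ab}=\max\{1,8m/(ab)\}$, and
\begin{equation}\label{eq:scale}
|X_a|\,|X_b|/h_{ab}\le13m .
\end{equation}
We apply Lemma~\ref{lem:matrix} to each $M_{ab}$, with $N=10m$ and with
$\eps'=\eps/(104J^2)$ in place of $\eps$. A line query takes at most
$\max\{a,b\}$ neighbor queries, and
\[
h_{ab}\max\{a,b\}\le\max\{2n,8m/a_0\}=O(n/\eps).
\]
This proves the bound on the number of queries.

Consider each way of choosing one container $C_{ab}$ for every ordered heavy pair
$(a,b)$. We look for a degree-preserving permutation $\sigma$ of $V$ that
exchanges $V(G)$ and $V(H)$, and whose restriction to $X_b$ lies in $C_{ab}$ for
all $(a,b)$. If such permutations exist, we pick one and put its restriction to
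$V(G)$ in $\calL$. The bound on $|\calL|$ holds since
$h_{ab}\le1+8m/a_0^2=O(n^2/(\eps^2m))$.

Suppose that $G$ and $H$ are isomorphic, and fix an automorphism $\pi$ of the
disjoint union that exchanges them. It induces an automorphism of each $M_{ab}$.
With probability at least $1-J^2\eps'\ge0.99$, every $M_{ab}$ has a container as
in Lemma~\ref{lem:matrix}. For this choice of containers, $\pi$ itself meets our
requirements, so some $\sigma$ is picked. Let
\[
S=\sum_{x,y\in V}|A(x,\sigma y)-A(x,\pi y)| .
\]
By~\eqref{eq:scale}, the terms with $x\in V_a$ and $y\in V_b$ contribute at most
$13\eps'm$ for each heavy pair. The terms with a given light $x$ contribute at
most $2\deg(x)$. Those with a given light $y$ contribute at most $2\deg(y)$, as
$\sigma$ and $\pi$ preserve degrees. Thus
\[
S\le13\eps'J^2m+8na_0=\eps m/4 .
\]
Finally, since $A(x,y)=A(\pi x,\pi y)$,
\begin{multline*}
|A(\sigma x,\sigma y)-A(x,y)|\\
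\le|A(\sigma x,\sigma y)-A(\sigma x,\pi y)|
+|A(\sigma x,\pi y)-A(\pi x,\pi y)| .
\end{multline*}
As $A$ is symmetric, the right-hand side sums to $2S$ over all ordered pairs.
Hence $\sigma$ fails to preserve at most $S$ unordered pairs. \qed
\end{proof}

\begin{lemma}\label{lem:select}
Let $\calL$ be a nonempty list of bijections. With
$O(\eps^{-1}\sqrt{m\ln(100|\calL|)})$ neighbor queries and with probability at
least $0.97$, we can estimate the costs of all its members to within $\eps m/8$.
\end{lemma}
\begin{proof}
Let $p=28\eps^{-1}\sqrt{\ln(100|\calL|)/m}$. If $p\ge1$, we read both graphs.
Otherwise, we query each entry of each adjacency list independently with
probability $p$. Then edges are seen independently, each with probability
$q=1-(1-p)^2\ge p$.

Fix $\sigma\in\calL$, and let $m_\sigma\le m$ be the number of edges of $G$ that
it maps to edges of $H$. Then $\cost(\sigma)=2(m-m_\sigma)$. The number of seen
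edges of $G$ that are mapped to seen edges of $H$ is binomial with parameters
$m_\sigma$ and $q^2$. By Chernoff's bound, it deviates from $q^2m_\sigma$ by more
than $\eps q^2m/16$ with probability at most
$2\exp(-\eps^2q^2m/768)\le0.02/|\calL|$. We take the union bound over $\calL$.

The expected number of queries is $4pm$. We give up if more than $400pm$ are
needed, which happens with probability at most $0.01$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
Construct $\calL$ by Lemma~\ref{lem:list}, and reject if it is empty. Estimate the
costs by Lemma~\ref{lem:select}. If some estimate is at most $\eps m/2$, accept and
output the corresponding bijection. Otherwise, reject. Since
$m\ln(100|\calL|)\le n^2\poly(\eps^{-1}\log n)$, the total number of queries is
$n\cdot\poly(\eps^{-1}\log n)$.

With probability at least $0.96$, the guarantees of both lemmas hold. If the graphs
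are isomorphic, some estimate is then at most $3\eps m/8$, and the output has cost
at most $5\eps m/8$. If they are $\eps$-far, every estimate is at least
$7\eps m/8$. \qed
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFK}
S.~Arora, A.~Frieze, and H.~Kaplan.
A new rounding procedure for the assignment problem with applications to dense
graph arrangement problems.
\emph{Mathematical Programming}, 92(1):1--36, 2002.

\bibitem{BS}
L.~Babai and E.~Szemer\'edi.
On the complexity of matrix group problems~I.
In \emph{FOCS}, pages 229--240, 1984.

\bibitem{BKN}
J.~Babu, A.~Khoury, and I.~Newman.
Every property of outerplanar graphs is testable.
In \emph{APPROX/RANDOM}, 2016.

\bibitem{BOT}
A.~Bogdanov, K.~Obata, and L.~Trevisan.
A lower bound for testing 3-colorability in bounded-degree graphs.
In \emph{FOCS}, pages 93--102, 2002.

\bibitem{CFI}
J.-Y.~Cai, M.~F\"urer, and N.~Immerman.
An optimal lower bound on the number of variables for graph identification.
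\emph{Combinatorica}, 12(4):389--410, 1992.

\bibitem{FM}
E.~Fischer and A.~Matsliah.
Testing graph isomorphism.
\emph{SIAM Journal on Computing}, 38(1):207--225, 2008.

\bibitem{FW}
M.~Frank and P.~Wolfe.
An algorithm for quadratic programming.
\emph{Naval Research Logistics Quarterly}, 3:95--110, 1956.

\bibitem{Gol19}
O.~Goldreich.
Testing isomorphism in the bounded-degree graph model.
Manuscript, 2019; revised 2025.

\bibitem{Gol21}
O.~Goldreich.
Open problems in property testing of graphs.
ECCC TR21-088, 2021.

\bibitem{GGR}
O.~Goldreich, S.~Goldwasser, and D.~Ron.
Property testing and its connection to learning and approximation.
\emph{Journal of the ACM}, 45(4):653--750, 1998.

\bibitem{KKR}
T.~Kaufman, M.~Krivelevich, and D.~Ron.
Tight bounds for testing bipartiteness in general graphs.
\emph{SIAM Journal on Computing}, 33(6):1441--1483, 2004.

\bibitem{KY}
M.~Kusumoto and Y.~Yoshida.
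Testing forest-isomorphism in the adjacency list model.
In \emph{ICALP}, 2014.

\bibitem{Nes}
Y.~Nesterov.
Smooth minimization of non-smooth functions.
\emph{Mathematical Programming}, 103(1):127--152, 2005.

\bibitem{NS}
I.~Newman and C.~Sohler.
Every property of hyperfinite graphs is testable.
\emph{SIAM Journal on Computing}, 42(3):1095--1112, 2013.

\bibitem{OWWZ}
R.~O'Donnell, J.~Wright, C.~Wu, and Y.~Zhou.
Hardness of robust graph isomorphism, Lasserre gaps, and asymmetry of random
graphs.
In \emph{SODA}, 2014.

\bibitem{OS}
K.~Onak and X.~Sun.
The query complexity of graph isomorphism: bypassing distribution testing lower
bounds.
In \emph{STOC}, 2018.

\bibitem{PR}
M.~Parnas and D.~Ron.
Testing the diameter of graphs.
\emph{Random Structures \& Algorithms}, 20(2):165--183, 2002.

\end{thebibliography}

\appendix

\section{Proof of Theorem~\ref{thm:dense}}\label{app:dense}

The adjacency matrix $A$ of the disjoint union is $1$-sparse, and a line query
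takes at most $n$ pair queries. Apply Lemma~\ref{lem:matrix} to $A$ with accuracy
$\eps/16$. From each container, pick a permutation exchanging $V(G)$ and $V(H)$ if
there is one. This gives a list $\calL$ of $\exp(\poly(\eps^{-1}\log n))$
bijections, and we reject if it is empty. If the graphs are isomorphic, then with
probability at least $15/16$, some member has $S\le(2n)^2\eps/16$, where $S$ is as
in the proof of Lemma~\ref{lem:list}. Its cost is at most $\eps n^2/4$.

Next, query each pair in each graph independently with probability
$p=\min\{1,28\sqrt{\ln(100|\calL|)}/(\eps n)\}$. For a fixed $\sigma$, count the
pairs that are queried in $G$, whose images are queried in $H$, and for which the
two answers differ. This count is binomial with parameters $\cost(\sigma)$ and
$p^2$. As in Lemma~\ref{lem:select}, we obtain all costs to within $\eps n^2/8$
with probability at least $0.97$, using $O(pn^2)$ queries. We accept if and only
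if some estimate is at most $\eps n^2/2$. \qed

\section{Lower Bounds}\label{app:lower}

In this section, we prove Theorem~\ref{thm:lower}. We encode a linear system in a
pair of graphs so that many queries are needed to learn each right-hand side. The
notation is independent of Sections~\ref{sec:pre}--\ref{sec:general}. We start
from the following known result.

\begin{lemma}[\cite{BOT}]\label{lem:bot}
There is a constant $\delta\in(0,1)$ such that, for every large $k$, there is a
$10k\times k$ matrix $W$ over $\bbF_2$ with the following properties. Each row has
three ones, each column has at most $30$ ones, and any set of at most $\delta k$
rows is linearly independent.
\end{lemma}

Given $n$ and $m$, we set
\[
d=\lceil10^5\max\{m/n,\ln n\}\rceil,\qquad k=\lfloor m/(662d^2)\rfloor .
\]
If $c$ is small and $n$ is large, then $k$ exceeds any given constant. Thus
$kd^2=\Theta(m)$ and $kd=\Theta(\min\{n,m/\log n\})$.

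Let $\calE$ be the set of rows of $W$, which we call \emph{equations}. An
\emph{index} is either a variable $v\in[k]$ or an equation $e\in\calE$. If $e$
involves the variables $u,v,w$, we put $K_e=\{u,v,w,e\}$. For $b\in\bbF_2^\calE$,
we construct random graphs $G$ and $H_b$ on the same vertex set.

For each index $j$ and each $s\in\bbF_2$, there is a \emph{block} $B_{j,s}$ with
vertices $(j,s,i,t)$, where $i\in[d]$ and $t\in\bbF_2$. A \emph{signing} $R$
assigns a bit, called a \emph{sign}, to each two-element subset of $[d]$. A block
\emph{carries} $R$ if $(j,s,i,t)$ and $(j,s,i',t')$ are adjacent exactly when
$i\ne i'$ and $t+t'=R(\{i,i'\})$. We choose signings $R_v$, $R_{e,0}$, $R_{e,1}$
and permutations $\phi_e$ of $[d]$ uniformly and independently. The graphs are as
follows.
\begin{itemize}
\item In both graphs, $B_{v,0}$ and $B_{v,1}$ carry $R_v$ for each variable $v$.
\item For each equation $e$, the block $B_{e,s}$ carries $R_{e,s}$ in $G$ and
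$R_{e,s+b_e}\circ\phi_e$ in $H_b$.
\item For each equation $e$ and each $a\in\bbF_2^{K_e}$ of even weight, there is a
set $U_{e,a}$ of $d$ further vertices. In both graphs, they are joined to all
vertices of the four blocks $B_{j,a_j}$ with $j\in K_e$.
\end{itemize}
This uses $124kd\le n/2$ vertices and at most $662kd^2\le m$ edges. On the
remaining vertices, we place the same fixed graph in $G$ and in $H_b$, so that
both have exactly $n$ vertices and $m$ edges.

\begin{lemma}\label{lem:yes}
If $b=Wx$ for some $x\in\bbF_2^k$, then $G$ and $H_b$ are isomorphic.
\end{lemma}
\begin{proof}
Put $x_e=b_e$ for each equation $e$. Map $(v,s,i,t)$ to $(v,s+x_v,i,t)$, map
$(e,s,i,t)$ to $(e,s+x_e,\phi_e^{-1}(i),t)$, and map $U_{e,a}$ onto $U_{e,a'}$,
where $a'_j=a_j+x_j$. The vector $a'$ has even weight because
$\sum_{j\in K_e}x_j=0$. Fixing the remaining vertices gives an isomorphism. \qed
\end{proof}

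\begin{lemma}\label{lem:no}
If $b$ is uniformly random, then with probability at least $9/10$, every bijection
from $G$ to $H_b$ has cost at least $kd^2/1920$.
\end{lemma}
\begin{proof}
By Hoeffding's inequality, with probability at least $1-2^ke^{-10k/8}$, every
$x\in\bbF_2^k$ violates at least $10k/4$ equations of the system $Wx=b$. Fix such
a vector $b$, and fix the permutations $\phi_e$. Only the signs remain random. In
either graph, the adjacency of a vertex pair is constant or is governed by exactly
one sign.

We call the $d$ vertices $(j,0,i,0)$ the \emph{base vertices} of $j$. A \emph{base
pair} consists of two base vertices of the same index. Distinct base pairs are
governed in $G$ by distinct signs. Given a bijection $\sigma$, we call a base pair
\emph{loose} if its image in $H_b$ is not governed by the same sign. The number
$P$ of loose pairs depends only on the images of the base vertices.

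Suppose first that $P\ge kd^2/240$. Whether a loose pair with sign $z$ is
preserved is a linear condition on $z$, or on $z+z'$ for another sign $z'$. In the
latter case, draw an arc from $z$ to $z'$. All out-degrees are at most one, so the
cycles are disjoint, and each has length at least two. After discarding one
condition from each cycle, we have at least $P/2$ linearly independent conditions.
These hold independently with probability $1/2$. Hence at least $P/8$ base pairs
are not preserved, except with probability $e^{-P/16}\le e^{-kd^2/3840}$. There
are at most $n^{11kd}$ ways to map the base vertices, and $d\ge10^5\ln n$. Thus,
with probability $1-o(1)$, all bijections with $P\ge kd^2/240$ have cost at least
$kd^2/1920$.

Now suppose that $P<kd^2/240$. We say that an index $j$ is \emph{placed} if at
least half of its base pairs are not loose. An index that is not placed has at
least $d^2/8$ loose pairs, so there are at most $k/30$ such indices. They belong
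to $K_e$ for at most $k$ equations $e$.

A base pair of $j$ that is not loose is mapped into a single block $B_{j,s}$, and
$s=b_j$ if $j$ is an equation. If $j$ is placed, one of its base vertices lies in
at least $(d-1)/2$ such pairs. Hence at least $d/2$ base vertices of $j$ are
mapped into one block, which we denote by $B_{j,x_j}$. Put $x_v=0$ for each
variable $v$ that is not placed.

By the choice of $b$, there are at least $k$ equations $e$ such that all indices
in $K_e$ are placed and $\sum_{j\in K_e}x_j=1$. For such an equation, no vertex of
$H_b$ has neighbors in all four blocks $B_{j,x_j}$ with $j\in K_e$. Indeed, it
would have to lie in $U_{e,a}$ for the vector $a=(x_j)_{j\in K_e}$, which has odd
weight. In $G$, however, each vertex of $U_{e,0}$ is adjacent to all base vertices
of these four indices. Thus at least $d/2$ of its edges are not preserved. The
cost is at least $k\cdot d\cdot d/2$. \qed
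\end{proof}

We list the neighbors of a block vertex inside its block in the order of their
coordinate $i$, and we list all other neighbors in a fixed order. Degrees do not
depend on the random choices or on $b$. Each neighbor or pair query can be
answered by at most one \emph{probe}, which specifies a graph, a block, and a
position $\{i,i'\}$, and returns the sign carried there.

\begin{lemma}\label{lem:simulate}
Let $\lambda=\sqrt{\delta/200}$. An algorithm that makes $q\le\lambda\delta kd/20$
probes to $(G,H_b)$ can be simulated exactly, given query access to $b$. For every
$b$, the simulation reads more than $\delta k$ bits of $b$ with probability at
most $1/10$.
\end{lemma}
\begin{proof}
The simulator draws all $R_v$ and $\phi_e$. A \emph{collision} at an equation $e$
consists of a probe to $G$ at a position $p$ and a probe to $H_b$ at a position
$p'$, each in either block of $e$, such that $\phi_e(p')=p$. We say that $e$
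becomes \emph{exposed} when a probe creates a collision at $e$ or brings the number
of probes to the blocks of $e$ above $\lambda d$.

Before this happens, distinct probes to the blocks of $e$ refer to distinct signs,
whatever $b_e$ is. The simulator answers them with fresh random bits. When $e$
becomes exposed, the simulator reads $b_e$, completes $R_{e,0}$ and $R_{e,1}$ at
random consistently with its earlier answers, and uses them for the current and
all later probes. This produces the correct distribution.

At most $q/(\lambda d)\le\delta k/20$ equations receive more than $\lambda d$
probes. To bound collisions, fix $e$ and consider the modified run in which new
probes to the blocks of $e$ are always answered with fresh bits. This run is
independent of $\phi_e$, and it agrees with the actual run until $e$ is exposed.
Its first $\lfloor\lambda d\rfloor$ probes to these blocks form at most
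$(\lambda d)^2/4$ pairs with one probe in each graph. Each pair is a collision
with probability $1/\binom d2\le4/d^2$. Thus these probes contain a collision with
probability at most $\lambda^2$.

The expected number of exposed equations is therefore at most
$\delta k/20+10k\lambda^2=\delta k/10$. Markov's inequality completes the proof.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:lower}]
Choose the constant $\eps_0$ so that $\eps_0m\le kd^2/1920$. Suppose that an
$\eps_0$-tester makes at most $\lambda\delta kd/20$ queries. Run the simulation of
Lemma~\ref{lem:simulate}, and reject if it tries to read more than $\delta k$
bits.

If $b=Wx$ for a uniformly random $x$, this procedure accepts with probability at
least $2/3-1/10>1/2$ by Lemma~\ref{lem:yes}. If $b$ is uniformly random, it accepts
with probability at most $1/3+1/10<1/2$ by Lemma~\ref{lem:no}. By
Lemma~\ref{lem:bot}, however, any set of at most $\delta k$ coordinates of $Wx$ is
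uniformly distributed. The two acceptance probabilities must therefore be equal, a
contradiction. Hence $\Omega(kd)=\Omega(\min\{n,m/\log n\})$ queries are
necessary. \qed
\end{proof}

\end{document}
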